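\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The mean-field equation of state for the Ising model\\ via a maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the nearest-neighbour Ising model on $\Z^d$, $d\geq5$, obeys
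Landau's equation of state $h=a(\beta_c-\beta)m+bm^3$ near its critical point,
on both sides of $\beta_c$ and with a power-law error. This gives Widom scaling
and exact asymptotics for the spontaneous magnetization and the critical
isotherm. The main tool is a complex form of the Ding--Song--Sun inequality:
an arbitrary real field never brings the zeros of a ferromagnetic partition
function closer to the real space. We obtain it from a maximum principle on a
half-plane, in which the imaginary part of a field serves as time.
\end{abstract}

\section{Introduction and main result}

Landau theory predicts that, near the Curie point, the magnetization $m$ of a
ferromagnet in a field $h$ solves a cubic equation
$h=a(\beta_c-\beta)m+bm^3$. Above four dimensions this is expected to be
asymptotically exact. For the nearest-neighbour Ising model, Aizenman
\cite{Aiz82} and Aizenman and Fern\'andez \cite{AF86} established the
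corresponding critical exponents, through upper and lower bounds that differ by
constant factors. We prove the equation itself in every dimension $d\geq5$. In
particular, Widom's scaling hypothesis \cite{Wid65} holds with the mean-field
scaling function.

The argument has two parts. A maximum principle first shows that, at high
temperature, the magnetization in an arbitrary real field is holomorphic in a
strip whose width is controlled by the zero-field model. We then exchange a
small part of each coupling for a Gaussian random field. This yields an
approximate self-consistency equation for $m$ at every scale, with a holomorphic
right-hand side. Comparing the scales leaves only a cubic polynomial.

\paragraph{Related work.}
The closest result we know is that of Panis \cite{Pan24}, who proved that
$(\beta_c-\beta)\chi(\beta)$ converges as $\beta\uparrow\beta_c$ for $d\geq5$.
We recover it with a rate. To our knowledge, the two-sided bounds of
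\cite{AF86} were the best available for the magnetization.

Our maximum principle is adapted from Ho's proof \cite{Ho26} of the
Ding--Song--Sun inequality \cite{DSS23}; see also \cite{ABBD26}. From
\cite{Ho26} we take the three-point deficit on a half-plane, the use of FKG
positivity to fix the sign in its equation, and the induction that supplies the
boundary values. We apply these to the argument of the partition function.
Borgnia, Chung and Shapiro \cite{BCS26} used the real inequality to study the
Lee--Yang gap in the plane, and Camia, Jiang and Newman \cite{CJN23} proved that
the first Lee--Yang zero is monotone in the couplings. Gaussian decoupling is
used with the Ding--Song--Sun inequality in \cite{BD24}. The idea of deriving an
approximate mean-field equation from the infrared bound is due to Biskup and
Chayes \cite{BC03}, and our covariance comparison follows Newman \cite{New80}.

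\subsection{Setting and statement}

A \emph{model} is a finite set $V$ with couplings $J_{uv}=J_{vu}\geq0$. Its
edges are the pairs with $J_{uv}>0$. For $f\in\mathbb C^V$, put
\[
 Z(f)=\sum_{\sigma\in\{\pm1\}^V}
 \exp\Big\{\sum_{u<v}J_{uv}\sigma_u\sigma_v+f\cdot\sigma\Big\}.
\]
Where $Z(f)\neq0$, let $\langle\cdot\rangle_f$ be the normalized average, and
write $m_u(f)=\langle\sigma_u\rangle_f$ and
$\Sigma_f(u,v)=\partial_{f_v}m_u(f)$. Inequalities between vectors hold entry by
entry, $e_v$ is a coordinate vector, and $\one=\sum_ve_v$.

The \emph{torus model} has $V=(\Z/L\Z)^d$, with $L\geq4$ even, and coupling
$\beta$ between nearest neighbours. For $h>0$, let
\[
 m(\beta,h)=\lim_{L\to\infty}m_0(h\one),\qquad
 m^*(\beta)=m(\beta,0)=\lim_{h\downarrow0}m(\beta,h).
\]
Let $G_\beta(x)$ be the zero-field two-point function on $\Z^d$, let
$\chi(\beta)=\sum_xG_\beta(x)$, and let $\beta_c$ be the critical point.
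Throughout,
\[
 \delta=\beta_c-\beta,
\]
which may have either sign. The constants $c,C,\eps>0$ depend only on $d$ and
may change from line to line.

\begin{theorem}[Equation of state]
\label{thm:main}
Let $d\geq5$. There are $a,b>0$ such that, for $|\delta|\leq c$ and
$0\leq h\leq c$, the magnetization $m=m(\beta,h)$ satisfies
\begin{equation}
\label{eq:main}
 \bigl|h-a\delta m-bm^3\bigr|\leq Cm\,(m^2+|\delta|)^{1+\eps}.
\end{equation}
\end{theorem}

\begin{corollary}
\label{cor:amplitudes}
Let $d\geq5$. As $\beta\downarrow\beta_c$, $h\downarrow0$ and
$\beta\uparrow\beta_c$ respectively,
\[
 m^*(\beta)=\sqrt{\frac{a|\delta|}{b}}\,\bigl(1+O(|\delta|^\eps)\bigr),\quad
 m(\beta_c,h)=\Big(\frac hb\Big)^{1/3}\bigl(1+O(h^\eps)\bigr),\quad
 \chi(\beta)=\frac{1+O(\delta^\eps)}{a\delta}.
\]
For $u\in\R$ and $w\geq0$, the quantity
$\lambda^{-1}m(\beta_c-\lambda^2u,\lambda^3w)$ converges as
$\lambda\downarrow0$ to the largest real root of $aux+bx^3=w$.
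\end{corollary}

\begin{proof}
By Lemma~\ref{lem:apriori}, $m=O(|\delta|^{1/2}+h^{1/3})$, and $m^*>0$ for
$\beta>\beta_c$ by \cite{ABF87}. Divide \eqref{eq:main} by $m$. Then set $h=0$,
set $\delta=0$, or let $h\downarrow0$ with $\delta>0$. In the last assertion,
every limit point is a nonnegative root. That root is unique unless $w=0$ and
$u<0$, a case covered by the first formula.
\end{proof}

\begin{remark}
Two constants determine all three amplitudes, as universality predicts. We do
not determine the zero-field susceptibility for $\beta>\beta_c$, since the error
in \eqref{eq:main} cannot be differentiated at $h=0$ there.
\end{remark}

The input from the maximum principle holds on every finite graph.

\begin{definition}
A vector $\theta\in[0,\infty)^V$ is \emph{admissible} if $Z(i\tilde\theta)>0$
for all $0\leq\tilde\theta\leq\theta$. Its \emph{tube} is
$T(\theta)=\{f\in\mathbb C^V:|\im f_v|\leq\theta_v\text{ for all }v\}$.
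\end{definition}

\begin{theorem}[Complex Ding--Song--Sun inequality]
\label{thm:tube}
Let $\theta$ be admissible. Then $Z$ has no zero in $T(\theta)$, and
\begin{equation}
\label{eq:complex-dss}
 |\im m_o(f)|\leq\im m_o(i\theta)\qquad(f\in T(\theta),\ o\in V).
\end{equation}
\end{theorem}

For $\theta=\lambda e_v$ and $\lambda\downarrow0$, \eqref{eq:complex-dss} reduces
to the upper bound in \eqref{eq:dss} below.

\section{Correlation inequalities and a priori bounds}

We use the Griffiths, FKG and GHS inequalities freely, along with four further
facts about an arbitrary model.

Ding, Song and Sun \cite{DSS23} proved that, for $g\in\R^V$ and
$k\in[0,\infty)^V$,
\begin{equation}
\label{eq:dss}
 m_o(k+g)+m_o(k-g)\leq2m_o(k),\qquad 0\leq\Sigma_g(u,v)\leq\Sigma_0(u,v).
\end{equation}
In particular, $m_o$ is concave on $[0,\infty)^V$.

The Lee--Yang theorem \cite{LY52} states that $Z(f)\neq0$ when all
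$\re f_v>0$. Summing over $\sigma_v$ and passing to a limit gives
\begin{equation}
\label{eq:ly}
 \re m_v(f)\geq0\qquad\text{if }\re f\geq0\text{ and }Z(f)\neq0.
\end{equation}
It also shows that the limit $m(\beta,h)$ exists and is analytic and strictly
increasing in $h>0$.

Shlosman \cite{Shl86} proved that
\begin{equation}
\label{eq:shlosman}
 (-1)^{j-1}\partial_{f_{v_1}}\cdots\partial_{f_{v_{2j}}}\log Z(0)\geq0.
\end{equation}
Repeated vertices are allowed, as one sees by attaching leaves with couplings
tending to infinity.

Lebowitz \cite{Leb74} proved that, for independent copies $\sigma,\sigma'$ in a
nonnegative field, $(\sigma_x+\sigma'_x)(\sigma_y+\sigma'_y)$ and
$(\sigma_u-\sigma'_u)(\sigma_v-\sigma'_v)$ are negatively correlated. Adding the
inequality with the two pairs exchanged gives
\begin{equation}
\label{eq:lebowitz}
 \Cov(\sigma_x\sigma_y,\sigma_u\sigma_v)\leq
 \langle\sigma_x\sigma_u\rangle\langle\sigma_y\sigma_v\rangle
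 +\langle\sigma_x\sigma_v\rangle\langle\sigma_y\sigma_u\rangle
 -2m_xm_ym_um_v.
\end{equation}

Now let $d\geq5$. For $\beta<\beta_c$ and small $h>0$,
\begin{equation}
\label{eq:inputs}
 G_\beta(x)\leq\frac C{(1+|x|)^{d-2}},\qquad
 \chi(\beta)\leq\frac C\delta,\qquad
 ch^{1/3}\leq m(\beta_c,h)\leq Ch^{1/3}.
\end{equation}
The first bound is the position-space form of the infrared bound \cite{FSS76}
(see \cite{DP24}), the second is from \cite{Aiz82}, and the third is from
\cite{AF86,ABF87}. On the torus, by \cite{LPS24},
\begin{equation}
\label{eq:unfold}
 \Sigma_0(0,x)\leq\sum_{n\in\Z^d}G_\beta(x+Ln).
\end{equation}
For any $\beta>0$ and $h>0$, the infrared bound \cite{FSS76} says that the
Fourier transform of $\Sigma_{h\one}(0,\cdot)$ is at most $C/(\beta|p|^2)$ at
$p\neq0$. At $p=0$ it is at most $m_0(h\one)/h$, by concavity. Parseval's
identity therefore gives, for $\beta\geq\beta_c/2$,
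\begin{equation}
\label{eq:bubble}
 \sum_x\Sigma_{h\one}(0,x)\leq\frac{m_0(h\one)}h,\qquad
 \sum_x\Sigma_{h\one}(0,x)^2\leq C+L^{-d}h^{-2}.
\end{equation}

For $0\leq x<1$, let $h_\beta(x)=\inf\{h>0:m(\beta,h)\geq x\}$. This function
vanishes on $[0,m^*]$ and inverts $m(\beta,\cdot)$ on $[m^*,1)$.

\begin{lemma}
\label{lem:apriori}
For all small $x\geq0$,
\begin{equation}
\label{eq:apriori}
 |h_\beta(x)-h_{\beta_c}(x)|\leq2d|\delta|x,\qquad
 cx^3\leq h_{\beta_c}(x)\leq Cx^3.
\end{equation}
In particular, $m(\beta,h)\leq C(|\delta|^{1/2}+h^{1/3})$ near $(\beta_c,0)$.
\end{lemma}

\begin{proof}
On the torus, the Griffiths and GHS inequalities give
$0\leq\partial_\beta m_0\leq2d\,m_0\,\partial_hm_0$. The inverse function of
$h\mapsto m_0(h\one)$ thus has $\beta$-derivative in $[-2dx,0]$ at $x$. These
inverses converge to $h_\beta$. The rest follows from \eqref{eq:inputs}.
\end{proof}

\begin{lemma}
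\label{lem:weak}
On the torus, let $g$ be a random real field with $\E|g_u|\leq\lambda$ for all
$u$. Then $\E\,\Sigma_g(x,z)\geq\Sigma_0(x,z)-5m_0(\lambda\one)$.
\end{lemma}

\begin{proof}
Let $|g|=(|g_u|)_u$. By FKG, $|m_u(g)|\leq m_u(|g|)$. The function
$\sigma_x+\sigma_z-\sigma_x\sigma_z$ is nondecreasing, so FKG and then Griffiths'
inequality give
\[
 \langle\sigma_x\sigma_z\rangle_g
 \geq\langle\sigma_x\sigma_z\rangle_{|g|}-2m_x(|g|)-2m_z(|g|)
 \geq\Sigma_0(x,z)-2m_x(|g|)-2m_z(|g|).
\]
Also $m_x(g)m_z(g)\leq m_x(|g|)$. Finally, concavity gives
$\E\,m_u(|g|)\leq m_u(\lambda\one)$.
\end{proof}

\section{Maximum principle in a complex field}

\subsection{Reduction to one site}

Call a model \emph{good} if $Z$ has no zero in the tube of any admissible
vector. In a good model, let $\Theta$ be the continuous argument of $Z$ on these
tubes that vanishes on $\R^V$. Its derivatives in $\re f_v$ and $\im f_v$ are
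$\im m_v$ and $\re m_v$. Moreover,
$\Theta(\bar f)=\Theta(-\bar f)=-\Theta(f)$. By compactness, admissibility
survives small changes of $\theta$ and $J$.

Single out $o\in V$. Let $W$ be the model on $V\setminus\{o\}$, let
$k=(J_{ou})_{u\in W}$, and write $f=(f_o,f')$. If $W$ is good and $f'$ lies in
one of its tubes, put $Z_\pm=Z_W(f'\pm k)$, $\Theta_\pm=\Theta_W(f'\pm k)$, and
\[
 \Delta(f')=\Theta_+-\Theta_-,\qquad
 \xi=\re f_o+\tfrac12\log|Z_+/Z_-|,\qquad
 \alpha=\im f_o+\tfrac12\Delta(f').
\]
Summing over $\sigma_o$ gives
\begin{equation}
\label{eq:one-site}
 Z(f)=2|Z_+Z_-|^{1/2}e^{i(\Theta_++\Theta_-)/2}\cosh(\xi+i\alpha).
\end{equation}
At $f=i\theta$ the prefactor is positive, $\xi=0$, and
$\alpha=\theta_o+\Theta_W(k+i\theta')$.

\begin{lemma}
\label{lem:one-site}
Suppose that all models with fewer than $|V|$ vertices are good.
\begin{enumerate}
\item[(i)] A vector $\theta$ is admissible if and only if $\theta'$ is admissible
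for $W$ and $\theta_o+\Theta_W(k+i\theta')<\pi/2$.
\item[(ii)] For admissible $\theta$, the function $Z$ has no zero in $T(\theta)$
if and only if $|\alpha|<\pi/2$ on $T(\theta)$. If $V$ is good, then
\begin{equation}
\label{eq:two-point}
 |\Delta(f')|\leq2\Theta_W(k+i\theta')\qquad(f'\in T(\theta'))
\end{equation}
for each admissible $\theta'$ with $\Theta_W(k+i\theta')<\pi/2$.
\item[(iii)] If $V$ is good, then on its tubes
\begin{equation}
\label{eq:argument}
 \Theta(f)=\tfrac12(\Theta_++\Theta_-)+\arctan(\tanh\xi\tan\alpha),\qquad
 m_o(f)=\tanh(\xi+i\alpha).
\end{equation}
At $f=g+i\theta$, with $g$ real and $\theta$ admissible, we have
$\theta_o\leq\alpha<\pi/2$. Hence $\Theta(g+i\theta)$ is nondecreasing in $g$.
\item[(iv)] If $V$ is good and $\theta$ is admissible, there is
$y^*\in(0,\pi/2]$ such that, for $y\geq0$, the vector $\theta+ye_o$ is admissible
exactly when $y<y^*$. For such $y$ and for $g\geq0$,
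\[
 \Theta\bigl(g+i(\theta+ye_o)\bigr)\geq\arctan\bigl(\tanh g_o\,\cot(y^*-y)\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $|V|$, we may use the lemma for $W$, with any vertex singled
out. For empty $W$ we have $Z_W=1$ and $\Theta_W=0$.

(i) Let $\theta'$ be admissible for $W$. Then $\Theta_W(k+i\theta')$ is
nonnegative by (iii) and nondecreasing in $\theta'$ by \eqref{eq:ly}. The
equivalence now follows from \eqref{eq:one-site}.

It remains to show that $\theta'$ is admissible whenever $\theta$ is. After a
small increase of the couplings at $o$, we may assume that all entries of $k$ are
positive. Raise the coordinates of $\theta'$ from zero, one at a time, and denote
the current vector by $\tilde\theta$. The quantity
$2\re Z_W(k+i\tilde\theta)=Z(0,i\tilde\theta)$ is bounded below by a positive
constant. So $\Theta_W(k+i\tilde\theta)$ stays below a fixed number less than
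$\pi/2$ while $\tilde\theta$ is admissible. By (iv) for $W$, admissibility is
never lost.

(ii) By \eqref{eq:one-site}, $Z$ vanishes exactly when $\xi=0$ and
$\alpha\in\pi/2+\pi\Z$. We can make $\xi=0$ by changing $\re f_o$, which does not
affect $\alpha$. Since $\alpha$ is continuous and vanishes on $\R^V$, the first
claim follows. For \eqref{eq:two-point}, let $\theta_o$ increase to
$\pi/2-\Theta_W(k+i\theta')$.

(iii) Formula \eqref{eq:argument} follows from \eqref{eq:one-site} and (ii). By
(iii) for $W$, we have $\Delta(g'+i\theta')\geq0$, so $\alpha\geq\theta_o$. Then
\begin{equation}
\label{eq:imtanh}
 \im m_o=\frac{\sin2\alpha}{\cosh2\xi+\cos2\alpha}
\end{equation}
is nonnegative. The vertex $o$ was arbitrary.

(iv) By (i), $y^*=\pi/2-\theta_o-\Theta_W(k+i\theta')$. By (iii), replacing $g$
by $g_oe_o$ can only lower $\Theta$. Now use \eqref{eq:argument}.
\end{proof}

\subsection{The deficit and its positivity}

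Let $W$ be a model such that all models with at most $|W|$ vertices are good.
Fix $v\in W$, a vector $\bar k\geq0$ with $\bar k_v=0$, an admissible $\theta$, a
number $0<\varepsilon\leq\theta_v$, and $f\in T(\theta-\varepsilon e_v)$. Let
$y^*$ be given by Lemma~\ref{lem:one-site}(iv) at the vertex $v$. For $q\geq0$,
$r\in\R$ and $0\leq y<y^*$, define
\[
 f^0=\bar k+qe_v+i(\theta+ye_v),\qquad
 f^\pm=f\pm\bar k+(r\pm q+iy)e_v.
\]
Let $\Theta^0,\Theta^\pm$ be the values of $\Theta_W$ at these fields, and set
\[
 D(q,r,y)=2\Theta^0-\Theta^++\Theta^-,\qquad
 \Omega=\{(q,r,y):\Theta^0(q,y)<\pi/2\}.
\]
Thus $q$ is an increment and $r$ a background field, as in \cite{Ho26}. By
\eqref{eq:argument} at the vertex $v$,
\begin{equation}
\label{eq:explicit}
\begin{aligned}
 \Theta^0&=c^0+\arctan\bigl(\tanh(\xi^0+q)\tan(\alpha^0+y)\bigr),\\
 \Theta^\pm&=c^\pm+\arctan\bigl(\tanh(\xi^\pm+r\pm q)\tan(\alpha^\pm+y)\bigr),
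\end{aligned}
\end{equation}
where $c^0,c^\pm,\xi^0,\xi^\pm,\alpha^0,\alpha^\pm$ do not depend on $(q,r,y)$.
We have $0<\alpha^0+y<\pi/2$ for $y<y^*$. Thanks to the margin $\varepsilon$, we
have $|\alpha^\pm+y|<\pi/2$ on the closed interval $[0,y^*]$.

\begin{lemma}[Positivity of the deficit]
\label{lem:positivity}
Assume that
\begin{enumerate}
\item[(a)] $D\geq0$ on $\Omega\cap\{q=0\}$;
\item[(b)] $\Theta^+-\Theta^-\leq\pi$ on $\Omega\cap\{q>0\}$;
\item[(c)] $\lim_{q\to\infty}D(q,0,y)\geq0$ for each $y<y^*$ with
$\lim_{q\to\infty}\Theta^0(q,y)<\pi/2$.
\end{enumerate}
Then $D\geq0$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $u^\bullet$ and $w^\bullet$ be the imaginary and real parts of
$m_v(f^\bullet)$, for $\bullet\in\{0,+,-\}$. Since
$\partial_{f_v}m_v=1-m_v^2$,
\begin{gather*}
 \partial_qD=2u^0-u^+-u^-,\qquad \partial_rD=u^--u^+,\qquad
 \partial_yD=2w^0-w^++w^-,\\
 \tfrac12\partial_q^2D=-2u^0w^0+u^+w^+-u^-w^-.
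\end{gather*}
Combining these identities gives
\begin{equation}
\label{eq:pde}
 u^0\,\partial_yD+\tfrac12\partial_q^2D
 +\tfrac12(w^+-w^-)\,\partial_qD+\tfrac12(w^++w^-)\,\partial_rD=0.
\end{equation}
Here $u^0>0$ by \eqref{eq:imtanh}. So \eqref{eq:pde} is a degenerate parabolic
equation on the half-plane $q\geq0$, with time $-y$.

By \eqref{eq:explicit}, $\Theta^0$ increases with $q$, and $\Theta^\pm$ are
Lipschitz in $q$, uniformly in $(r,y)$. Thus (a) and (b) give a constant $K$ with
\begin{equation}
\label{eq:barriers}
 D\geq-Kq,\qquad D\geq2\Theta^0-\pi\qquad\text{on }\Omega.
\end{equation}
In particular, $D\geq-\pi$. Suppose that $D$ takes a negative value. For small
$\eta>0$, the function $D+\eta(\pi/2-y)$, which dominates $D$, then has a
negative infimum on $\Omega$. Along the tail of a minimizing sequence,
\eqref{eq:barriers} keeps $q$ away from $0$ and $\Theta^0$ away from $\pi/2$.
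Lemma~\ref{lem:one-site}(iv) then keeps $y$ away from $y^*$.

We claim that $(q,r)$ stays bounded. Otherwise, pass to a subsequence on which
$y$ converges and $q$, $r+q$, $r-q$ converge in $[-\infty,\infty]$. Call the
last two limits $s^+$ and $s^-$, and suppose that at least one is infinite. If
$q$ has a finite limit, then $s^+=s^-=\pm\infty$. If $q\to\infty$, then
$s^+=+\infty$ or $s^-=-\infty$. Each $\Theta^\pm$ is monotone in $r\pm q$, so a
finite $s^\pm$ can be moved to one of $\pm\infty$ without increasing the limit of
$D$. Two cases remain.

If $s^+=s^-$, the limit of $\Theta^+-\Theta^-$ is the same as its limit along
$q=0$, $r\to s^+$. By (a) it is at most $2\Theta^0(0,y)$, so $\lim D\geq0$. If
$(s^+,s^-)=(+\infty,-\infty)$, then $\lim D\geq0$ by (c). Both cases contradict
the choice of the sequence.

The infimum is therefore attained at a point of $\Omega$ with $q>0$. There
$\partial_qD=\partial_rD=0$ and $\partial_q^2D\geq0$. Since $y$ can be increased
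within $\Omega$, we also have $\partial_yD\geq\eta$. This contradicts
\eqref{eq:pde}.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:tube}}

For $S\subset V$, we show that $Z$ has no zero in $T(\theta)$ whenever $\theta$
is admissible and vanishes outside $S$. We use lexicographic induction on
\[
 (|V|,\ \text{number of edges},\ |S|,\ \ell(S)),
\]
where $\ell(S)$ is the least graph distance between two points of $S$. The
hypothesis covers all values of the couplings.

If the graph is disconnected, $Z$ factorizes. If $S\subset\{o\}$, then
$Z(f)=K_+e^{f_o}+K_-e^{-f_o}$ with $K_\pm>0$ and $|\im f_o|<\pi/2$, so
$Z(f)\neq0$. In all other cases, choose $o,o'\in S$ at distance $\ell(S)$, and
let $v$ be the neighbour of $o$ on a shortest path to $o'$.

Let $\theta$ be admissible and supported in $S$, and let $f'\in T(\theta')$. Take
$\varepsilon>0$ so small that $\theta+\varepsilon e_v$ is admissible. We apply
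Lemma~\ref{lem:positivity} on $W=V\setminus\{o\}$ with the vector
$\hat\theta=\theta'+\varepsilon e_v$, the field $f'$, and
$\bar k=k-J_{ov}e_v$. In the model $V_q$ obtained by replacing $J_{ov}$ with $q$,
\[
 \Theta^+-\Theta^-=\Delta\bigl(f'+(r+iy)e_v\bigr).
\]
By Lemma~\ref{lem:one-site}(i), the vector $(0,\hat\theta+ye_v)$ is admissible
for $V_q$ at each point of $\Omega$.

\paragraph{Boundary of the half-plane.}
The model $V_0$ has one edge fewer, so it is good. Condition (a) is
\eqref{eq:two-point} for this model.

\paragraph{Edge of the admissible region.}
For $q>0$, the model $V_q$ has the original graph. The vector
$(0,\hat\theta+ye_v)$ vanishes outside $S'=(S\setminus\{o\})\cup\{v\}$. If
$v\in S$, then $|S'|<|S|$. Otherwise $|S'|=|S|$ and $\ell(S')<\ell(S)$. The
induction hypothesis and Lemma~\ref{lem:one-site}(ii) give $|\Delta|<\pi$, which
implies (b).

\paragraph{Infinite coupling.}
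Let $X=W\setminus\{v\}$ and $\tilde k=(J_{ou}+J_{vu})_{u\in X}$. As
$q\to\infty$ with $r=0$, \eqref{eq:argument} gives
\[
 \Theta^0\to\Theta_X(\tilde k+i\hat\theta|_X)+\hat\theta_v+y,\qquad
 \Theta^\pm\to\Theta_X(f'|_X\pm\tilde k)\pm(\im f'_v+y).
\]
The model in which $o$ and $v$ are merged has fewer vertices, so it is good. If
$\lim\Theta^0<\pi/2$, then \eqref{eq:two-point} for that model gives
$\lim D\geq2(\hat\theta_v-\im f'_v)\geq0$. This is (c).

\paragraph{Return to the original model.}
The point $(J_{ov},0,0)$ lies in $\Omega$, so $D\geq0$ there. Letting
$\varepsilon\downarrow0$ gives $\Delta(f')\leq2\Theta_W(k+i\theta')$. The same
bound holds for $\Delta(\bar f')=-\Delta(f')$. Hence
\[
 |\alpha|\leq\theta_o+\Theta_W(k+i\theta')<\pi/2\qquad\text{on }T(\theta),
\]
and $Z$ has no zero there. The induction is complete, and every model is good.

The last display now holds for every vertex $o$, by \eqref{eq:two-point}.
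Formula \eqref{eq:imtanh} gives
$|\im m_o(f)|\leq\tan|\alpha|\leq\im m_o(i\theta)$, which is
\eqref{eq:complex-dss}.\hfill$\square$

\subsection{Width of the tube}

\begin{lemma}
\label{lem:width}
Consider a model with degrees at most $2d$ and $\sum_z\Sigma_0(x,z)\leq K$ for
all $x$. Put $U=(8dK)^{-1/2}$ and $\lambda=U/(4K)$. Then $\lambda\one$ is
admissible, and $\im m_x(i\lambda\one)\leq U$ for all $x$.
\end{lemma}

\begin{proof}
For a set $F$ of edges, consider the model in which only these edges are kept,
and let $G_F$ be its zero-field two-point function. Put
$n_F(z)=2\lambda+2U^3\deg_F(z)$. By Griffiths' inequality,
$G_Fn_F\leq K(2\lambda+4dU^3)=U$. We show by induction on $|F|$ that, for all
$0\leq\theta\leq\lambda\one$,
\[
 Z_F(i\theta)>0,\qquad m_{F,x}(i\theta)=iu_F(x)\quad\text{with}\quad
 0\leq u_F\leq G_Fn_F.
\]
The magnetization is purely imaginary by spin-flip symmetry. If $x$ is isolated
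in $F$, then $u_F(x)=\tan\theta_x\leq2\lambda$. This also settles $F=\emptyset$.

Otherwise, let $\{x,y\}\in F$, $F'=F\setminus\{\{x,y\}\}$, and
$\tau=\tanh J_{xy}$. By induction and Theorem~\ref{thm:tube}, the function
$z\mapsto\Sigma_{F',z\theta}(x,y)$ is holomorphic near the closed unit disc. By
\eqref{eq:shlosman}, all terms of its Taylor series are nonnegative at $z=i$.
Thus
\[
 \gamma:=\langle\sigma_x\sigma_y\rangle_{F',i\theta}
 \geq G_{F'}(x,y)-u_{F'}(x)u_{F'}(y)\geq G_{F'}(x,y)-U^2.
\]
Restoring the edge multiplies $Z$ by $(1+\tau\gamma)\cosh J_{xy}>0$, and
\[
 u_F(x)=\frac{u_{F'}(x)+\tau u_{F'}(y)}{1+\tau\gamma},\qquad
 G_F(x,z)=\frac{G_{F'}(x,z)+\tau G_{F'}(y,z)}{1+\tau G_{F'}(x,y)}.
\]
Since $1+\tau\gamma\geq(1+\tau G_{F'}(x,y))(1-U^2)$, we obtain
\[
 0\leq u_F(x)\leq\frac{(G_Fn_{F'})(x)}{1-U^2}
 \leq(G_Fn_{F'})(x)+2U^3\leq(G_Fn_F)(x).\qedhere
\]
\end{proof}

Consider the torus model with $d\geq5$ and $\beta\leq\beta_c-s$, where
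$0<s\leq1$. By \eqref{eq:inputs} and \eqref{eq:unfold}, we may take $K=C/s$.
Theorem~\ref{thm:tube} and Lemma~\ref{lem:width} then show that, for every real
$g$, the function $y\mapsto m_x(g+y\one)$ is holomorphic for
$|\im y|<2cs^{3/2}$, with imaginary part bounded by $C\sqrt s$. The
Borel--Carath\'eodory inequality gives
\begin{equation}
\label{eq:strip}
 |\partial_ym_x(g+y\one)|\leq C/s\qquad(|\im y|<cs^{3/2},\ g\text{ real}).
\end{equation}

\section{Rank-one decoupling and the equation of state}

From now on, $d\geq5$.

\subsection{A self-consistency equation}

\begin{lemma}
\label{lem:self}
There is $c_1>0$ such that the following holds for small $t>0$ and
$|\delta|\leq t/(8d)$. There is an odd holomorphic function $M$ on
$\{|y|<c_1t^{3/2}\}$, real and nondecreasing on the real axis, with
$|M'|\leq C/t$, such that $m=m(\beta,h)$ satisfies
\begin{equation}
\label{eq:self}
 |m-M(h+tm)|\leq Ct^{1/2+1/72}
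 \qquad\text{whenever }h>0\text{ and }h+tm<c_1t^{3/2}.
\end{equation}
\end{lemma}

\begin{proof}
Work on the torus, and define
\[
 A=\frac1{4d}\sum_{\text{edges }\{u,v\}}(e_u+e_v)(e_u+e_v)^{\mathsf T}.
\]
This matrix is positive semidefinite, has nonnegative entries, and satisfies
$A\one=\one$. Let $\zeta$ be a centred Gaussian field with covariance $tA$.
Primes on $Z$, $m_x$ and $\Sigma$ refer to the model at inverse temperature
$\beta'=\beta-t/(4d)$. Note that $\beta'\leq\beta_c-t/(8d)$. Put
\[
 M_L(y)=\E\,m'_0(y\one+\zeta),\qquad
 \Phi(g)=L^{-d}\,\E\log Z'(g+\zeta).
\]
The function $M_L$ is odd, and nondecreasing on $\R$. By \eqref{eq:strip}, it is
holomorphic with derivative at most $C/t$ on $\{|y|<c_1t^{3/2}\}$, for some
$c_1\leq1/2$. Let $M$ be a locally uniform subsequential limit as $L\to\infty$.

Fix $h>0$, and let $m_L=m_0(h\one)$. The expectation $\E e^{\zeta\cdot\sigma}$
is proportional to $\exp\{\frac t{4d}\sum\sigma_u\sigma_v\}$, where the sum runs
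over edges. Weight a pair $(\sigma,\tilde\zeta)$ by the law of $\zeta$ times the
Boltzmann factor at $\beta'$ in the field $h\one+\tilde\zeta$. Then $\sigma$ has
the Gibbs law at $(\beta,h)$. Given $\sigma$, the field $\tilde\zeta$ has the law
of $tA\sigma+\zeta$. Given $\tilde\zeta$, the spins have the Gibbs law at
$\beta'$ in the field $h\one+\tilde\zeta$. Therefore
\begin{equation}
\label{eq:decoupling}
 m_L=\E\,m'_0\bigl((h+tm_L)\one+X+\zeta\bigr),\qquad X=tA(\sigma-m_L\one),
\end{equation}
with $\sigma$ and $\zeta$ independent. Define
\[
 \phi(y)=\Phi(y\one),\qquad \psi(y)=\E\,\Phi(y\one+X).
\]
By translation invariance, $\phi'=M_L$. By \eqref{eq:decoupling},
$\psi'(h+tm_L)=m_L$. By \eqref{eq:dss}, both second derivatives lie in $[0,C/t]$.

We show that $\psi-\phi$ is almost constant on $[-t,t]$. The vector $X$ is
centred and increasing in $\sigma$, and $|X_x|\leq2t$. Thus
\[
 \psi(y)-\phi(y)=\int_0^1\sum_x\Cov\bigl(X_x,\partial_x\Phi(y\one+\lambda X)\bigr)
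 \,\mathrm d\lambda.
\]
Let $\eta=5m'_0(4\sqrt t\,\one)$. For $\|g\|_\infty\leq3t$, \eqref{eq:dss} and
Lemma~\ref{lem:weak} give
\[
 \bigl(\Sigma'_0(x,z)-\eta\bigr)_+\leq L^d\partial_x\partial_z\Phi(g)
 \leq\Sigma'_0(x,z).
\]
Hence both functions
\[
 \lambda\sum_z\Sigma'_0(x,z)X_z-L^d\partial_x\Phi(y\one+\lambda X),\qquad
 L^d\partial_x\Phi(y\one+\lambda X)-\lambda\sum_z\bigl(\Sigma'_0(x,z)-\eta\bigr)_+X_z
\]
are nondecreasing in $X$. By FKG, their covariances with $X_x$ are nonnegative.
Put $K_L=\frac12\sum_z\Sigma'_0(0,z)\Cov(X_0,X_z)$, which does not depend on $y$.
We conclude that
\begin{equation}
\label{eq:almost-constant}
 |\psi(y)-\phi(y)-K_L|\leq
 \frac12\sum_z\min\{\Sigma'_0(0,z),\eta\}\,\Cov(X_0,X_z)\qquad(|y|\leq t).
\end{equation}

Let $L$ be large, depending on $\beta$, $t$ and $h$. By \eqref{eq:bubble},
$\Cov(X_0,X_\cdot)$ has $\ell^2$ norm at most $Ct^2$. By Griffiths' inequality
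and \eqref{eq:inputs}, $\eta\leq Ct^{1/6}$. Next,
\[
 \sum_{z\in\Z^d}\min\{G_{\beta'}(z),\eta\}^2\leq C\eta^{(d-4)/(d-2)}
 \leq Ct^{1/18}.
\]
Take $z\in[-L/2,L/2)^d$ in \eqref{eq:unfold}. The terms with $n\neq0$ then have
total sum tending to zero as $L\to\infty$, since $\chi(\beta')<\infty$. By
Cauchy--Schwarz, the right side of \eqref{eq:almost-constant} is at most
$Ct^{2+1/36}$.

Taylor's formula with step $w=t^{3/2+1/72}$ now gives
\[
 |\psi'(y)-\phi'(y)|\leq Ct^{2+1/36}/w+Cw/t\leq Ct^{1/2+1/72}
 \qquad(|y|\leq t/2).
\]
Take $y=h+tm_L$ and let $L\to\infty$ along the chosen subsequence.
\end{proof}

\subsection{Holomorphic approximation at every scale}

\begin{lemma}
\label{lem:scale}
There are $C_1,\rho_0>0$ such that the following holds whenever $\rho>0$ and
$C_1|\delta|^{1/2}\leq\rho\leq\rho_0$. We have $m^*(\beta)\leq\rho/4$. There is
an odd holomorphic function $H_\rho$ on $\{|z|\leq4\rho\}$, real on the real
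axis, such that
\[
 |H_\rho|\leq C\rho^3,\qquad
 |h_\beta(x)-H_\rho(x)|\leq C\rho^{3+1/36}\quad(m^*(\beta)\leq x\leq\rho).
\]
\end{lemma}

\begin{proof}
For large $C_1$, Lemma~\ref{lem:apriori} gives $m^*\leq\rho/4$ and
$h_\beta(\rho)\leq C\rho^3$. Apply Lemma~\ref{lem:self} with $t=\rho^2/\kappa^2$,
where $\kappa$ is a small constant to be fixed. Let $\mu=M'(0)\geq0$. Since $M'$
is even, the Schwarz lemma gives
\begin{equation}
\label{eq:schwarz}
 |M'(y)-\mu|\leq C|y|^2/t^4.
\end{equation}
For $m^*<x\leq\rho$, put $y(x)=h_\beta(x)+tx$. For small $\kappa$, we have
$y(x)\leq2t\rho=2\kappa t^{3/2}$, so \eqref{eq:self} applies. At $x=\rho$, it
combines with \eqref{eq:schwarz} to give
\[
 \rho\leq2t\rho\mu+C\kappa^2\rho+C\kappa^{-1}t^{1/72}\rho.
\]
Taking $\kappa$ small and then $\rho_0$ small yields $\mu\geq1/(4t)$.

By \eqref{eq:schwarz}, there is $c_2>0$, independent of $\kappa$, such that
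$|M'-\mu|\leq\mu/2$ on the disc $|y|\leq c_2t^{3/2}$. On this disc,
$|M(y)-M(\tilde y)|\geq|y-\tilde y|/(8t)$. So $M$ has a holomorphic inverse on
$\{|z|<c_2\sqrt t/8\}$, with $|M^{-1}(z)|\leq8t|z|$. Fix $\kappa<c_2/32$, and set
$H_\rho(z)=M^{-1}(z)-tz$. Then $|H_\rho|\leq C\rho^3$ for $|z|\leq4\rho$, and
\[
 |h_\beta(x)-H_\rho(x)|=|y(x)-M^{-1}(x)|\leq8t\,|M(y(x))-x|\leq Ct^{3/2+1/72}.
\]
The case $x=m^*$ follows by continuity.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

\paragraph{Comparison of scales.}
Fix $\beta$ near $\beta_c$, and let $\rho_j=2^{-j}\rho_0$. Let $N\leq\infty$ be
the supremum of the indices with $\rho_j\geq C_1|\delta|^{1/2}$. For $j<N$, the
difference $H_{\rho_j}-H_{\rho_{j+1}}$ is $O(\rho_j^3)$ on $\{|z|\leq2\rho_j\}$,
and it is $O(\rho_j^{3+1/36})$ on the segment $[\rho_j/4,\rho_j/2]$. By the
two-constants theorem, it is $O(\rho_j^{3+\eps})$ on $\{|z|\leq3\rho_j/2\}$, for
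some $\eps\in(0,1/36]$.

Write $H_{\rho_j}(z)=p_jz+b_jz^3+R_j(z)$, with $R_j(z)=O(z^5)$. Cauchy's
estimates give, for $|z|\leq\rho_j$,
\[
 |p_j-p_{j+1}|\leq C\rho_j^{2+\eps},\qquad
 |b_j-b_{j+1}|\leq C\rho_j^\eps,\qquad
 |R_j(z)-R_{j+1}(z)|\leq C\rho_j^{\eps-2}|z|^5.
\]
Also $|p_j|\leq C\rho_j^2$ and $|R_0(z)|\leq C|z|^5$. Summing over the coarser
scales shows that $|R_j|\leq C\rho_j^{3+\eps}$ on $\{|z|\leq\rho_j\}$. Let
$p(\beta)=p_N$ and $b(\beta)=b_N$, read as limits if $N=\infty$. Given $x$, use
Lemma~\ref{lem:scale} at the smallest scale $\rho_j\geq x$ with $j\leq N$. This
gives
\begin{equation}
\label{eq:cubic}
 h_\beta(x)=p(\beta)x+b(\beta)x^3+O\bigl((x+|\delta|^{1/2})^{3+\eps}\bigr)
 \qquad(m^*\leq x\leq\rho_0),
\end{equation}
with $|p(\beta)|\leq C|\delta|$.

\paragraph{The cubic coefficient.}
We have $p(\beta_c)=0$, so $b:=b(\beta_c)$ is positive by \eqref{eq:apriori}.
Subtract \eqref{eq:cubic} at $\beta_c$ from \eqref{eq:cubic} at $\beta$, and use
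\eqref{eq:apriori}. For $C_1|\delta|^{1/2}\leq x\leq\rho_0$, we obtain
\[
 |b(\beta)-b|\leq C|\delta|x^{-2}+Cx^\eps.
\]
The choice $x=|\delta|^{1/(2+\eps)}$ gives
$|b(\beta)-b|\leq C|\delta|^{\eps/(2+\eps)}$.

\paragraph{The linear coefficient.}
Let $P(\beta,h)$ be the limit of $P_L=L^{-d}\log Z(h\one)$, and put
\[
 \Gamma(\beta,x)=\sup_{h\geq0}\{hx-P(\beta,h)\}.
\]
Then $\partial_x\Gamma=h_\beta(x)$. Since $P$ is jointly convex, $\Gamma$ is
concave in $\beta$.

Fix a small $x>0$, and let $h_0=h_{\beta_c}(x)$, so that
$cx^3\leq h_0\leq Cx^3$. For $|\delta|\leq x^2$, Lemma~\ref{lem:apriori} gives
$m(\beta,h_0)\leq Cx$. By \eqref{eq:lebowitz} and \eqref{eq:bubble}, for large
$L$ and all these $\beta$,
\[
 \partial_\beta^2P_L(\beta,h_0)
 \leq C\sum_z\Sigma_{h_0\one}(0,z)^2
 +Cm_0(h_0\one)^2\sum_z\Sigma_{h_0\one}(0,z)\leq C.
\]
Hence $P(\beta,h_0)\leq P(\beta_c,h_0)-E(x)\delta+C\delta^2$ for some number
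$E(x)$. Inserting $h_0$ into the supremum gives
$\Gamma(\beta,x)\geq\Gamma(\beta_c,x)+E(x)\delta-C\delta^2$. The same bound at
$-\delta$, together with concavity, gives a matching upper bound. Thus
\begin{equation}
\label{eq:gamma}
 \Gamma(\beta,x)=\Gamma(\beta_c,x)+E(x)\delta+O(\delta^2)
 \qquad(|\delta|\leq x^2).
\end{equation}

Let $\rho\geq C_1|\delta|^{1/2}$ be small. Integrating \eqref{eq:cubic} gives
\[
 17\,\Gamma(\beta,2\rho)-16\,\Gamma(\beta,\rho)-\Gamma(\beta,4\rho)
 =18\,p(\beta)\rho^2+O(\rho^{4+\eps}),
\]
because the cubic term cancels. Subtract the same identity at $\beta_c$ and apply
\eqref{eq:gamma}. We find a number $a_\rho$, independent of $\beta$, with
\[
 p(\beta)=a_\rho\delta+O(\delta^2\rho^{-2}+\rho^{2+\eps}).
\]
For large $n$, take $\rho=2^{-2n/(4+\eps)}$, and write $a_n$ for $a_\rho$. With
$\eps'=\eps/(4+\eps)$,
\[
 p(\beta)=a_n\delta+O(2^{-n(1+\eps')})\qquad(|\delta|\leq2^{-n}).
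\]
Comparing $n$ and $n+1$ at $\delta=2^{-n-1}$ gives
$|a_n-a_{n+1}|\leq C2^{-n\eps'}$. So $a_n$ converges to some $a$, and
$p(\beta)=a\delta+O(|\delta|^{1+\eps'})$ for both signs of $\delta$. After
decreasing $\eps$, \eqref{eq:cubic} becomes
\begin{equation}
\label{eq:absolute}
 h_\beta(x)=a\delta x+bx^3+O\bigl((x^2+|\delta|)^{3/2+\eps}\bigr)
 \qquad(m^*\leq x\leq\rho_0).
\end{equation}

\paragraph{Recovery of the relative error.}
Put $x_0=|\delta|^{(1+\eps)/2}$. For $x\geq x_0$, the error in
\eqref{eq:absolute} is at most $Cx(x^2+|\delta|)^{1+\eps/2}$, as required. This
settles $\delta=0$.

Let $\delta>0$, so that $m^*=0$. By concavity of $m$, for $0<x\leq x_0$,
\begin{equation}
\label{eq:squeeze}
 \frac1{\chi(\beta)}\leq\frac{h_\beta(x)}x\leq\frac{h_\beta(x_0)}{x_0}
 =a\delta+O(\delta^{1+\eps/2}).
\end{equation}
Since $\chi(\beta)\leq C/\delta$, this shows that $a>0$. Next apply
\eqref{eq:strip} with $g=0$ and $s=\delta$, and let $L\to\infty$. The odd
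function $m(\beta,\cdot)$ is holomorphic on $\{|h|<c\delta^{3/2}\}$, with
derivative at most $C/\delta$. Therefore
$m(\beta,h)\geq\chi(\beta)h-Ch^3\delta^{-4}$ for $0\leq h<c\delta^{3/2}$. At
$h=h_\beta(x_0)$, this gives
\[
 \chi(\beta)\leq\frac{x_0}{h_\beta(x_0)}+C\delta^{\eps-1}
 =\frac{1+O(\delta^{\eps/2})}{a\delta}.
\]
Both ends of \eqref{eq:squeeze} thus equal $a\delta+O(\delta^{1+\eps/2})$. This
proves the required bound for $x\leq x_0$.

Finally, let $\delta<0$ be small. The right side of \eqref{eq:absolute} is
negative at $x=\frac12\sqrt{a|\delta|/b}$, whereas $h_\beta\geq0$. Hence
$m^*>\frac12\sqrt{a|\delta|/b}\geq x_0$, and the range $x<x_0$ does not occur.

In every case, taking $x=m(\beta,h)$ gives \eqref{eq:main}. This proves
Theorem~\ref{thm:main}.\hfill$\square$

\end{document}
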